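\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\kron}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\smcol}[2]{\left(\begin{smallmatrix}#1\\#2\end{smallmatrix}\right)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
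\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Subpolynomial exceptional sets for thin orbits in $\SL(2,\ZZ)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin group, thin semigroup, local-global conjecture, reciprocity obstruction, larger sieve}

\begin{abstract}
Let $\Gamma\subseteq\SL(2,\ZZ)$ be a group with a parabolic element and critical exponent sufficiently close to $1$. We prove that a linear functional on an orbit of $\Gamma$ misses only $N^{o(1)}$ admissible integers up to $N$. The bound supplied by the circle method is $N^{1-\epsilon_0}$ for a small $\epsilon_0>0$. For semigroups of nonnegative matrices, where Rickards and Stange found that all squares can be missed, we prove the same result outside $N^{o(1)}$ square classes. Given a zero-free half-plane for Dirichlet $L$-functions, finitely many square classes suffice. In particular, these orbits have no cubic or other odd power obstructions. With no hypothesis on the exponent, we also show that a non-elementary group with a parabolic element has no reciprocity obstruction, which answers a question of Rickards and Stange for these groups.
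\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subseteq\SL(2,\ZZ)$ be a group or semigroup, $\ell$ a primitive row vector, and $v$ a primitive column vector. We study the set
\[
\cS=\{\ell\gamma v:\gamma\in\Gamma\}\subseteq\ZZ .
\]
An integer is \emph{admissible} if it lies in $\cS$ modulo every positive integer and is not excluded by its sign. It is \emph{exceptional} if it is admissible but not in $\cS$. The local-global principle predicts that a thin orbit which grows quickly enough has only finitely many exceptional integers.

For general thin groups, the known results save a small power over the trivial bound. Bourgain and Kontorovich \cite{BK10} showed that there are $O(N^{1-\epsilon_0})$ exceptions up to $N$ when $\Gamma$ is a finitely generated free group without parabolics whose limit set has dimension $\delta>0.99995$. Zhang \cite{Zha16} proved a bound of the same shape for finitely generated groups with parabolics and $\delta>593/594$. The circle method also gives density one in Zaremba's conjecture \cite{BK14}. Recent preprints of Shkredov \cite{Shk26} and Zhang \cite{Zha26} announce that conjecture in full. Their argument enlarges the alphabet as it goes, and does not treat the orbits of a prescribed group.

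The prediction itself turned out to need correction. Haag, Kertzer, Rickards and Stange \cite{HKRS} disproved it for Apollonian packings. Rickards and Stange \cite{RS} then found thin semigroups in $\SL(2,\ZZ)$, with $\delta$ arbitrarily close to $1$, having orbits in which every square is exceptional. They call this a \emph{reciprocity obstruction}. They conjecture, for one such semigroup, that nothing else is missed beyond a finite set. They also leave open whether there are obstructions to families other than squares, and whether there are obstructions for groups. A bound of $N^{1-\epsilon_0}$ says nothing about these questions, because the families concerned have only about $N^{1/2}$, $N^{1/3},\dots$ elements up to $N$.

In this paper we bring the exceptional set below every power of $N$, for all $\Gamma$ with a parabolic element and $\delta$ close to $1$. For groups, nothing has to be removed. For semigroups we remove certain square classes, as we must by \cite{RS}. We do not prove that the remaining exceptions are finite in number, and our threshold for $\delta$ is extremely close to $1$.

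The proof uses no spectral gap. As in \cite{Zha16}, a parabolic element places many arithmetic progressions inside $\cS$. Their moduli factor as $xy$. We take $x$ prime and $y$ very smooth, so that a short record of the residues of $n$ determines it modulo every $y$. An exceptional $n$ with a given record is then confined to very few classes modulo most $x$, and Gallagher's larger sieve \cite{Gal} applies. The main work is to show that the quadratic character is the only character modulo $x$ which can prevent this confinement.

Several other ideas are borrowed. Sieving by progressions of represented integers goes back to Vaughan's work on the Erd\H{o}s--Straus equation \cite{Vau}. Our records play the part of the fingerprints in the container method \cite{BMS15,ST15}. We use Linnik's device of applying the large sieve to a power of a character sum, and we remove characters of small order by a choice of primes, as in \cite{BMS67}.

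\section{Statements of results}

Let $\|\gamma\|$ be the largest absolute value of an entry of $\gamma$, and define
\[
\delta(\Gamma)=\liminf_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le T\}}{2\log T}.
\]
For a finitely generated non-elementary group, this is the Hausdorff dimension of the limit set. Semigroups contain the identity. We work in two settings, neither of which requires finite generation.
\begin{itemize}
\item[(G)] $\Gamma$ is a non-elementary subgroup of $\SL(2,\ZZ)$ with a parabolic element.
\item[(S)] $\Gamma$ is a semigroup of nonnegative matrices in $\SL(2,\ZZ)$ with a parabolic element, and $\ell,v$ are nonnegative. Here we consider only positive integers $n$.
\end{itemize}
Call $n$ \emph{$M$-admissible} if it is congruent modulo $M$ to an element of $\cS$. An admissible integer is $M$-admissible for every $M$. Put
\[
\delta_0=1-10^{-31},\qquad \kappa=10^{-32},\qquad \cE(N)=\exp\big((\log N)^{1-\kappa}\big)=N^{o(1)}.
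\]
These constants have not been optimized. Implied constants may depend on $\Gamma,\ell,v$.

\begin{theorem}[Proof in Section~\ref{sec:proofs}]\label{thm:group}
In setting \textup{(G)}, suppose $\delta(\Gamma)>\delta_0$. There is a modulus $M$ such that only $O(\cE(N))$ of the $M$-admissible integers in $[-N,N]$ lie outside $\cS$. Only $O(\exp((\log\log N)^{1/\kappa}))$ of these are prime.
\end{theorem}

In particular, the values of a nonconstant polynomial cannot contain an obstructed family of positive relative density. There are finitely generated thin groups which satisfy the hypotheses and miss arbitrarily many admissible integers \cite[Theorem 1.3]{Zha16}. For those, no finite union of progressions in $\cS$ covers even a density one set of admissible integers \cite[Section 1.2]{Zha16}.

Following \cite[Definition 2.4]{RS}, say that $\cS$ has a \emph{reciprocity obstruction} if it contains a square modulo every positive integer, but contains no square. Question 10.1 of \cite{RS} asks whether this can happen for a group. Here we need no hypothesis on $\delta$.

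\begin{theorem}[Proof in Section~\ref{sec:groups}]\label{thm:squares}
In setting \textup{(G)}, the set $\cS$ has no reciprocity obstruction.
\end{theorem}

For semigroups, the sharpest statement uses the following input.
\begin{itemize}
\item[(Z)] There is $\sigma_0<1$ such that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\sigma_0$.
\end{itemize}
A proof of (Z) with $\sigma_0=7/8$ is given in the recent preprint \cite{Ope26}. We keep (Z) as an explicit hypothesis wherever it is used. The \emph{squarefree part} of $n$ is the squarefree $d$ with $n=dm^2$.

\begin{theorem}[Proof in Section~\ref{sec:proofs}]\label{thm:semigroup}
In setting \textup{(S)}, suppose $\delta(\Gamma)>\delta_0$. There is a modulus $M$, and for each large $N$ a set $\cD(N)$ of squarefree integers, with the following properties.
\begin{enumerate}
\item Among the $M$-admissible $n\le N$ whose squarefree part is not in $\cD(N)$, only $O(\cE(N))$ lie outside $\cS$.
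\item The set $\cD(N)$ has $O(\cE(N))$ elements, each of which divides $M$ or exceeds $\log N$.
\item If \textup{(Z)} holds, every element of $\cD(N)$ divides $M$.
\end{enumerate}
\end{theorem}

The next consequence does not need (Z).

\begin{corollary}[Proof in Section~\ref{sec:proofs}]\label{cor:powers}
Under the hypotheses of Theorem~\ref{thm:semigroup}, fix integers $a,j\ge1$. Suppose that $j$ is odd, or that the squarefree part of $a$ does not divide $M$. Then the set of $m\geq 1$ for which $am^j$ is $M$-admissible but not in $\cS$ has density zero.
\end{corollary}

Finally, we return to the main example of \cite{RS}. Write $L=\sm1101$ and $R=\sm1011$. Let $\Psi$ be the set of nonnegative $\sm abcd\in\Gamma_1(4)$ with $\kron ab=1$. By \cite[Proposition 2.2]{RS}, this is a semigroup which preserves $\kron xy$ on nonnegative vectors $\smcol xy$ with $y$ odd. Let $\Gamma'_m$ be the semigroup generated by the elements of $\Psi$ with entries at most $m$. It is finitely generated, and its limit set has dimension less than $1$ \cite[Section 7.3]{RS}.

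\begin{theorem}[Proof in Section~\ref{sec:explicit}]\label{thm:explicit}
Assume \textup{(Z)}, and let $m$ be sufficiently large. The positive integers up to $N$ which are not first entries of vectors in $\Gamma'_m\smcol23$ are the squares and $O(\cE(N))$ others.
\end{theorem}

Section~\ref{sec:glue} describes the progressions contained in $\cS$. Section~\ref{sec:many} uses the growth of $\Gamma$ to show that most moduli carry many residues. Section~\ref{sec:characters}, the core of the paper, weights these residues so that their non-real character sums are small. Section~\ref{sec:sieve} contains the sieve, and the last three sections prove the results above.

We use the additive and multiplicative large sieve inequalities, the fundamental lemma of sieve theory, and the Siegel--Walfisz theorem in their standard forms \cite{IK}. The symbol $\EE$ denotes a uniform average, and a bar over a residue denotes its inverse.

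\section{Behaviour of moduli and residues under a parabolic element}\label{sec:glue}

Write $a(\gamma),c(\gamma),d(\gamma)$ for the usual entries of $\gamma$. After conjugation we may assume that $L^w\in\Gamma$ for some $w\ge1$. In (S), the parabolic elements are powers of $L$ or $R$, so at most an exchange of coordinates is needed.

Choose $V\in\Gamma$ with $c_0:=c(V)>0$ and $\tr V\ge2$. In (G), a conjugate of $L^{\pm w}$ will do. In (S), where we always assume $\delta(\Gamma)>\delta_0$, any element which is not upper triangular will do. For $j>0$, the entry $c(V^j)=-c(V^{-j})$ is a positive multiple of $c_0$. Choose $A,B\in\SL(2,\ZZ)$ such that $A$ has bottom row $\ell$ and $B$ has first column $v$. Then $\cS=c(A\Gamma B)$.

Let $\Pi$ be the set of primes dividing $2w\,c(V^4)$, and put $j_0=14|\Pi|+7$. Let $E$ be the largest divisor of $4w\prod_{j=1}^{j_0}c(V^j)$ composed of primes in $\Pi$, and set
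\[
M=E^4.
\]
The image of $\Gamma$ in $\SL(2,\ZZ/M\ZZ)$ is a group in both settings.

\begin{definition}
For $\tau\in\SL(2,\ZZ/M\ZZ)$, put $e(\tau)=\gcd(c(\tau),M)$, and call $\tau$ \emph{good} if $e(\tau)\mid E$. For good $\tau$, a matrix $\gamma\in\SL(2,\ZZ)$ has \emph{type $\tau$} if
\[
c(\gamma)\equiv c(\tau)\Mod M,\qquad a(\gamma)\equiv a(\tau),\quad d(\gamma)\equiv d(\tau)\Mod{w\,e(\tau)}.
\]
Its \emph{modulus} is $q=c(\gamma)/e(\tau)$, and its \emph{residue} is the unit $d(\gamma)\bmod q$.
\end{definition}

The modulus may be negative. It is coprime to $M$, and its class modulo $E^3$ depends only on $\tau$. Hence so does $\kron e{|q|}$, for any positive $e$ composed of primes in $\Pi$. Note that $V^j$ is good for $0<|j|\le j_0$.

\begin{lemma}\label{lem:split}
Let $n$ be $M$-admissible. There are classes $\tau_L,\tau_R$ of elements of $A\Gamma$ and $\Gamma B$ such that $n\equiv c(\tau_L\tau_R)\Mod M$, and such that $\tau_LV^i$ and $V^i\tau_R$ are good for $|i|\le3$.
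\end{lemma}

\begin{proof}
Let $n\equiv c(A\gamma B)$. Take $p\in\Pi$, with $p^r\,\|\,E$. At most one $j\in[0,j_0]$ makes $AV^j$ upper triangular modulo $p^{r+1}$, because two such values $j<j'$ would give $p^{r+1}\mid c(V^{j'-j})$. The same holds for $V^{-j}\gamma B$. After removing these at most $2|\Pi|$ values, seven consecutive values remain. Take $j$ to be the middle one, and put $\tau_L=AV^j$, $\tau_R=V^{-j}\gamma B$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\gamma_1,\gamma_2$ have good types $\tau_1,\tau_2$, coprime moduli $q_1,q_2$, and residues $r_1,r_2$. Put $e_i=e(\tau_i)$ and $\tau=\tau_1\tau_2$. Suppose that
\begin{equation}\label{eq:glue}
t\equiv c(\tau)\Mod{we_1e_2},\qquad t\equiv e_2q_2r_1\Mod{q_1},\qquad tr_2\equiv e_1q_1\Mod{q_2}.
\end{equation}
\begin{enumerate}
\item There is $k\in w\ZZ$ with $t=c(\gamma_1L^k\gamma_2)$.
\item If $\tau$ is good and $t\equiv c(\tau)\Mod M$, then $\gamma_1L^k\gamma_2$ has type $\tau$ and residue $-e_1q_1\overline{e_2q_2}$.
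\item In \textup{(S)}, suppose $\gamma_1\in A\Gamma V\cup\Gamma V$, $\gamma_2\in V\Gamma B\cup V\Gamma$, and $t\ge\tr(V)c(\gamma_1)c(\gamma_2)$. Then $k\ge0$, so $L^k\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $a_i,c_i,d_i$ for the entries of $\gamma_i$. For $\gamma=\gamma_1L^k\gamma_2$ we have
\begin{equation}\label{eq:identities}
c(\gamma)=c_1a_2+d_1c_2+kc_1c_2,\qquad c_1a(\gamma)=a_1c(\gamma)-c_2,\qquad c_2d(\gamma)=d_2c(\gamma)-c_1.
\end{equation}
By \eqref{eq:glue}, the integer $t-c_1a_2-d_1c_2$ is divisible by the pairwise coprime numbers $we_1e_2,q_1,q_2$. This gives (1).

For (2), put $e=e(\tau)$ and compare the second identity in \eqref{eq:identities} with the same identity for $\tau=\tau_1\tau_2$. Since $we_1e\mid M$, we find $c_1(a(\gamma)-a(\tau))\equiv0\Mod{we_1e}$, so $a(\gamma)\equiv a(\tau)\Mod{we}$. The third identity treats $d(\gamma)$ in the same way, and also gives the residue.

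In (3), nonnegativity gives $d_1/c_1\le d(V)/c_0$ and $a_2/c_2\le a(V)/c_0$. Hence $c_1a_2+d_1c_2\le t$.
\end{proof}

We refer to this operation as \emph{gluing}. The next lemma records its effect on Jacobi symbols. The factor $\sgn y$ is what distinguishes groups from semigroups. The relevance of the real place was pointed out in \cite[Section 10]{RS}.

\begin{lemma}\label{lem:sign}
Let $\tau_L,\tau_R$ be as in Lemma~\ref{lem:split}, and put $e_L=e(\tau_L)$, $e_R=e(\tau_R)$. Let $\gamma'$ have type $\tau_LV^{-1}$, modulus $q$ and residue $r$, and let $\gamma'L^kV$ have type $\tau_L$, modulus $y$ and residue $r_1$. Suppose that $x>0$ is coprime to $y$, that $e_Rx\equiv c(\tau_R)\Mod M$, and that $n\equiv e_Rxr_1\Mod y$. Then
\[
\kron yx=\varsigma_0\kron n{|y|}\cdot\begin{cases}\sgn y&\text{if }q>0,\\1&\text{if }q<0,\end{cases}
\]
where $\varsigma_0=\pm1$ depends only on $\tau_L$, $\tau_R$ and $\kron r{|q|}$.
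\end{lemma}

\begin{proof}
Write $\approx$ for equality up to a sign depending only on these data. For odd coprime $a,b$, quadratic reciprocity says
\[
\kron a{|b|}\kron b{|a|}=(-1)^{(a-1)(b-1)/4}(a,b)_\infty,
\]
where $(a,b)_\infty$ is $-1$ if $a,b<0$ and is $1$ otherwise. By \eqref{eq:identities}, we have $c_0r_1\equiv-e(\tau_LV^{-1})q\Mod y$ and $e_Ly\equiv c_0r\Mod q$. Thus $\kron y{|q|}\approx1$, and
\[
\kron yx\approx\kron x{|y|}\approx\kron n{|y|}\kron{-q}{|y|}\approx\kron n{|y|}(-q,y)_\infty.\qedhere
\]
\end{proof}

\section{Moduli with many residues}\label{sec:many}

From here through Section~\ref{sec:proofs}, assume $\delta(\Gamma)>\delta_0$. Fix the constants
\[
\theta=10^{-3},\qquad D=10^4,\qquad \alpha=\theta/D=10^{-7},\qquad \rho=10^{-26},\qquad \eta=10^{-30}.
\]

\begin{lemma}\label{lem:variance}
Let $\PP$ be a finite nonnegative measure, of total mass $\|\PP\|$, on pairs $(q,r)$ with $1\le q\le X$ and $r\in\ZZ/q\ZZ$. Put $\cR(t)=\sum_{q}q\,\PP(q,t\bmod q)$. Then
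\[
\sum_{|t|\le2X}\big|\cR(t)-\|\PP\|\big|^2\ll\log X\sum_{m>1}(X+m^2)\,m\sum_{b\bmod m}\PP\big(m\mid q,\ r\equiv b\Mod m\big)^2 .
\]
\end{lemma}

\begin{proof}
Expand $\cR$ in additive characters. The constant term is $\|\PP\|$. The coefficient of $\exp(2\pi iat/m)$, for $a/m$ reduced, is $\sum_b\PP(m\mid q,r\equiv b)\exp(-2\pi iab/m)$. Split $m$ into dyadic ranges, apply the dual large sieve to each range, and use Parseval's identity modulo $m$.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $C\in\{A,V\}$, and let $\tau$ be the class of an element of $C\Gamma$, with $\tau$ and $\tau V^{-1}$ good. Fix a sign $s$, with $s=+1$ in \textup{(S)}, and let $X$ be large. Consider the integers $t\equiv c(\tau)\Mod M$ with $X^{1-\rho}\le|t|\le X$, taken positive in \textup{(S)}. For all but $X^{1-\rho/20}$ of them, there is a probability measure $\nu_y$ on the units modulo $y=t/e(\tau)$ with the following properties.
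\begin{enumerate}
\item Each point of the support is the residue of a matrix $\gamma'L^kV\in C\Gamma V$ of type $\tau$ and modulus $y$. Here $\gamma'$ has type $\tau V^{-1}$, a modulus $q$ of sign $s$, and a residue $r$. The symbol $\kron r{|q|}$ is the same for all points and all $y$.
\item Each point has mass at most $X^{10\rho-1}$.
\item If $m\mid y$ and $1\le m\le X^{\rho/100}$, then each class modulo $m$ has mass $O(m^{-1}\log X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=X^\rho$ and $T=X/K^7$. Call an integer \emph{rough} if all its prime factors below $K^{1/10}$ lie in $\Pi$.

\textbf{Finding many rows.} Multiplying elements of $\Gamma$ by one of finitely many fixed elements, we obtain $\gg T^{2-\eta}$ matrices $\gamma\in C\Gamma$ with $\|\gamma\|\le T$ and $\gamma\equiv\tau V^{-3}\Mod M$. By the divisor bound, each value of $c(\gamma)$ occurs $O(T^{1+\eta/2})$ times, so we may assume $|c(\gamma)|\ge T^{1-2\eta}$. Each bottom row now occurs $O(T^{2\eta})$ times. Keep $\gg T^{2-3\eta}$ matrices with distinct bottom rows.

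\textbf{Making the modulus rough.} Choose one of these $\gamma$ uniformly at random. Choose $k_1\in M\ZZ\cap[K,2K]$ uniformly among the values for which $c(\gamma L^{k_1}V)$ is rough. Next choose $k_2\in M\ZZ$, with $K\le|k_2|\le2K$ and with the sign of $s\,c(\gamma L^{k_1}V)$, uniformly among the values for which
\[
\gamma'=\gamma L^{k_1}VL^{k_2}V
\]
has $c(\gamma')$ rough. By \eqref{eq:identities}, each prime outside $\Pi$ excludes at most one class of $k_i$. The fundamental lemma therefore leaves $\gg K/\log K$ choices at each step.

The matrix $\gamma'$ has type $\tau V^{-1}$. By \eqref{eq:identities}, its modulus $q$ has sign $s$ and satisfies $|q|\asymp K^2|c(\gamma)|$, so $T\le|q|\ll TK^2$. Let $r=d(\gamma')$, and let $\PP$ be the law of $\gamma'$ conditioned on the more likely value of $\kron r{|q|}$.

For fixed $k_1,k_2$, the bottom row of $\gamma'$ is the image of that of $\gamma$ under a fixed automorphism of $\ZZ^2$. Hence, for all $m$ and $b$,
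\begin{equation}\label{eq:rows}
\PP\big(m\mid q,\ r\equiv b\Mod m\big)\ll X^{4\eta}(1/m+1/T)^2 .
\end{equation}
If $m\le X^{\rho/100}$ is coprime to $M$, then $q$ is a linear function of $k_2/M$ whose slope is invertible modulo $m$. Thus
\begin{equation}\label{eq:qclass}
\PP\big(q\equiv b\Mod m\big)\ll m^{-1}\log X .
\end{equation}

\textbf{Covering most $t$.} Apply Lemma~\ref{lem:variance} to the pairs $(|q|,c_0r)$, under $\PP$ or its restriction to any event. Only $K^{1/10}\le m\ll TK^2$ contribute, and $\sum_m\PP(m\mid q)\ll X^\eta$. By \eqref{eq:rows}, the resulting bound is
\[
\ll X^{6\eta}\max_{K^{1/10}\le m\ll TK^2}(X+m^2)\Big(\frac1m+\frac m{T^2}\Big)\ll X^{1+6\eta-\rho/10}.
\]
Use this for each event $q\equiv b\Mod m$ in \eqref{eq:qclass}, including $m=1$, and call the corresponding function $\cR_{m,b}$. By Chebyshev's inequality,
\[
\big|\cR_{m,b}(t)-\PP(q\equiv b\Mod m)\big|\le\frac1{2m}\qquad\text{for all such }m,b,
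\]
apart from $O(X^{1+6\eta-\rho/10+4\rho/100})$ values of $t$. This is fewer than $X^{1-\rho/20}$.

For a remaining $t$, give each $\gamma'$ with $t\equiv c_0r\Mod q$ the weight $|q|\PP(\gamma')/\cR_{1,0}(t)$. Glue $\gamma'$ to $V$, which has modulus $1$. This gives a matrix of modulus $y$ and residue $-e(\tau V^{-1})q\,\overline{c_0}$. Let $\nu_y$ be the distribution of this residue. Then (1) holds, and (3) follows from \eqref{eq:qclass}. Distinct $q$ give distinct residues, since $|q|<|y|$. By \eqref{eq:rows} with $m=|q|$, each has mass $O(X^{4\eta}K^2/T)$, which proves (2).
\end{proof}

\section{Cancellation in character sums over residues}\label{sec:characters}

Let $\Lambda$ be $V\Gamma V$ or $V\Gamma B$. For a function $f$ on $(\ZZ/x\ZZ)^\times$, put $\widehat f(\chi)=\EE_rf(r)\overline\chi(r)$. A character $\chi$ is \emph{non-real} if $\chi^2\ne1$.

\begin{definition}
An \emph{ensemble} of type $\tau$ in $\Lambda$ at scale $X$ consists of a set $\cX$ of at least $X/(\log X)^2$ primes in $[X,2X]$, and for each $x\in\cX$ a function $f_x\ge0$ of mean $1$ on $(\ZZ/x\ZZ)^\times$. We require each point in the support of $f_x$ to be the residue of a matrix in $\Lambda$ of type $\tau$ and modulus $x$.

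The \emph{height} is $\max_x\|f_x\|_\infty$. The \emph{$J$-defect} is the maximum of $(\sum_{\chi\in\Sigma}|\widehat f_x(\chi)|^2)^{1/2}$ over $x\in\cX$ and sets $\Sigma$ of at most $J$ non-real characters modulo $x$. The ensemble is \emph{full} if $\cX$ omits at most $X/(\log X)^2$ of the primes $x\in[X,2X]$ with $e(\tau)x\equiv c(\tau)\Mod M$.
\end{definition}

Lemma~\ref{lem:basic} gives full ensembles in $V\Gamma V$ of height at most $X^{11\rho}$ at every large scale $X$, when $\tau$ is the class of an element of $\Gamma$ and $\tau,\tau V^{-1}$ are good. The map $\sm abcd\mapsto\sm dbca$ reverses products, fixes $L$, preserves nonnegativity and moduli, and inverts residues. Applying it, we get the same conclusion in $V\Gamma B$, when $\tau$ is the class of an element of $\Gamma B$ and $\tau,V^{-1}\tau$ are good. We call all these ensembles \emph{basic}.

Our aim is an ensemble of small defect. The next proposition shows that defects multiply under gluing. It is essential that the main term has no constant factor.

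\begin{proposition}\label{prop:step}
Let $\tau_1,\tau_2$ and $\tau=\tau_1\tau_2$ be good. Let $P$ be large, let $P^{20}\le Q\le P^{D^4}$, and put $T=P^{10}Q$. Suppose we are given
\begin{itemize}
\item an ensemble $(f_p)_{p\in\cP}$ of type $\tau_1$ in $V\Gamma V$ at scale $P$, with height at most $P^\theta$ and $P^\alpha$-defect at most $\mu$, where $\mu\le P^{\alpha/10}$;
\item an ensemble $(g_q)_{q\in\cQ}$ of type $\tau_2$ in $\Lambda$ at scale $Q$, with height at most $P^{\alpha/10}$ and $1$-defect at most $\lambda$, where $\lambda\le1$.
\end{itemize}
Then there is a full ensemble of type $\tau$ in $\Lambda$ at scale $T$, with height at most $P^{10}$ and $P^\theta$-defect at most
\[
\lambda\mu+P^{-\alpha/4}.
\]
\end{proposition}

\begin{proof}
Write $e,e_1,e_2$ for $e(\tau),e(\tau_1),e(\tau_2)$. Averages over $p,p'$ run over $\cP$, and those over $q,q'$ run over $\cQ$. Note that $\log T\ll\log P$.

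\textbf{Setting up the weights.} Replace $f_p(r)$ by $f_p(r\overline{e_2})$ and $g_q(r)$ by $g_q(e_1\overline r)$. This preserves heights and defects. Extend all functions on units by zero, and put
\[
W_t(p,q)=f_p(t\overline q)\,g_q(t\overline p).
\]
Let $x\in[T,2T]$ be prime, with $t=ex\equiv c(\tau)\Mod M$. If $W_t(p,q)>0$, then Lemma~\ref{lem:glue} gives a matrix in $\Lambda$ of type $\tau$, modulus $x$ and residue $-e_1p\,\overline{e_2q}$. We shall weight this residue in proportion to $W_t(p,q)$.

Let $J=\lfloor P^\alpha\rfloor$. Split the Fourier expansions as
\[
f_p=f_p^0+f_p^\sharp+f_p^\flat,\qquad g_q=g_q^0+g_q^1 .
\]
Here $f_p^0=1+\beta_p\kron\cdot p$ and $g_q^0=1+\beta_q\kron\cdot q$ come from the real characters, with $|\beta_p|,|\beta_q|\le1$. The part $f_p^\sharp$ comes from the non-real characters whose coefficients exceed $\mu/\sqrt J$ in absolute value. There are fewer than $J$ of these, so $\EE|f_p^\sharp|^2\le\mu^2$. All five parts are real and bounded by $\Delta=2P^\theta$. Below, $F_p$ stands for $f_p$ or one of its parts, and $G_q$ for $g_q$ or one of its parts.

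\textbf{Removing the dependence on $t$ modulo $q$.} Put $C_q(p,p')=\sum_\xi|\widehat G_q(\xi)|^2\overline\xi(p)\xi(p')$, the sum being over characters modulo $q$. We claim that all but $O(T/P)$ positive integers $t\le2eT$ satisfy
\begin{equation}\label{eq:decouple}
\EE_q\Phi(q)G_q(t\overline p)G_q(t\overline{p'})=\EE_q\Phi(q)C_q(p,p')+O(\|\Phi\|_\infty/P)
\end{equation}
simultaneously for all $p,p'$ and all functions $\Phi$ of period $pp'$.

Indeed, $G_q(t\overline p)G_q(t\overline{p'})$ has mean $(1-1/q)C_q(p,p')$ over $t\bmod q$. Subtract this mean, multiply by the indicator of $q\equiv b\Mod{pp'}$, and average over $q$. Call the result $S_{p,p',b}(t)$. It is a trigonometric polynomial with nonzero frequencies $a/q$. The squares of the absolute values of its coefficients, summed also over $b$, total at most $\Delta^4/|\cQ|$. By the large sieve,
\[
\sum_{t\le2eT}\sum_{p,p',b}|S_{p,p',b}(t)|^2\ll P^2(T+Q^2)\Delta^4/|\cQ|\ll TP^{-7}.
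\]
So the inner sum is at most $P^{-4}$ for all but $O(T/P)$ values of $t$. Cauchy--Schwarz in $b$ gives \eqref{eq:decouple}.

The same proof with a single factor $g_q(t\overline p)$ gives $\EE_{p,q}W_t=\EE_p\EE_qf_p(t\overline q)+O(\Delta/P)$. The inner average on the right is a function of $t\bmod p$ with mean $1-1/p$. Its average over $p$ therefore has variance $O(\Delta^2(|\cP|^{-1}+P^2/T))$ in $t$. Hence
\begin{equation}\label{eq:mass}
\EE_{p,q}W_t(p,q)=1+O(P^{-1/4})
\end{equation}
for all but $O(TP^{-1/3})$ values of $t$.

\textbf{Two bilinear inequalities.} For functions $a$ on $\cP$ and $b$ on $\cQ$ bounded by $1$, put
\[
I(a,b)=\EE_{p,q}\,a(p)b(q)F_p(t\overline q)G_q(t\overline p).
\]
We claim that, apart from $O(TP^{-1/3})$ values of $t$, all such $a,b$ satisfy
\begin{align}
|I(a,b)|^2&\le\EE_q\sum_{\xi\bmod q}|\widehat G_q(\xi)|^2\,\big|\EE_p\,a(p)\overline\xi(p)F_p(t\overline q)\big|^2+O(P^{-1/4}),\label{eq:first}\\
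|I(a,b)|^2&\le\EE_p\sum_{\chi\bmod p}|\widehat F_p(\chi)|^2\,\big|\EE_q\,b(q)\overline\chi(q)G_q(t\overline p)\big|^2+O(P^{-1/4}).\label{eq:second}
\end{align}
For \eqref{eq:first}, apply Cauchy--Schwarz in $q$, expand the square, and use \eqref{eq:decouple} with $\Phi(q)=F_p(t\overline q)F_{p'}(t\overline q)$.

For \eqref{eq:second}, apply Cauchy--Schwarz in $p$, expand the square, and write
\[
F_p(t\overline q)F_p(t\overline{q'})=\Big(1-\frac1p\Big)\sum_\chi|\widehat F_p(\chi)|^2\overline\chi(q)\chi(q')+h_p(t;q,q').
\]
The function $h_p$ is $O(\Delta^2)$, has period $p$ in each variable, and has mean zero in $t$. The first term contributes at most the main term of \eqref{eq:second}. The squared absolute value of the contribution of $h_p$ is at most
\[
\EE_{q,q'}\big|\EE_p\,h_p(t;q,q')G_q(t\overline p)G_{q'}(t\overline p)\big|^2 .
\]
Expand this and apply \eqref{eq:decouple}, first in $q$ and then in $q'$. The result is $H(t)+O(\Delta^6/P)$, where
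\[
H(t)=\EE_{p,p',q,q'}\,h_p(t;q,q')h_{p'}(t;q,q')C_q(p,p')C_{q'}(p,p').
\]
The kernels $C_q$ are positive semidefinite, so $H(t)\ge0$. The terms with $p\ne p'$ have mean zero over $t\bmod pp'$. Thus the average of $H$ over $t\le2eT$ is $O(\Delta^8(|\cP|^{-1}+P^2/T))=O(P^{-9/10})$. It follows that $H(t)\le P^{-1/2}$ for all but $O(TP^{-1/3})$ values of $t$. This proves \eqref{eq:second}.

\textbf{Discarding large character sums.} Put $\varpi=P^{-1/20}$. Call a nontrivial primitive character $\Theta$ of conductor at most $T^2$ \emph{$\cP$-large} if $|\EE_p\Theta(p)|$ or $|\EE_p\beta_p\Theta(p)|$ exceeds $\varpi$. Define \emph{$\cQ$-large} in the same way.

Let $k$ be minimal with $P^k\ge T^4$, so that $k=O(1)$. The multiplicative large sieve, applied to the $k$th power of the sum, gives
\[
\sum_\Theta|\EE_p\beta_p\Theta(p)|^{2k}\ll(T^4+(2P)^k)\,k!\,|\cP|^{-k}\ll(\log P)^{2k},
\]
and likewise without $\beta_p$. Since $P^k\le T^4P$, at most $T^{1/2}$ characters are $\cP$-large. Since $Q^6\ge T^4$, the same argument with $k=6$ shows that at most $P^{2/3}$ characters are $\cQ$-large.

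Discard the $O(T^{1/2})$ primes $x$ which divide the conductor of a large character of either kind. Discard also those for which $t=ex$ was excluded above. The proportion of $q\in\cQ$ which are conductors of $\cP$-large characters is at most $P^{-1/4}$, and so is the proportion of $p\in\cP$ which are conductors of $\cQ$-large characters. Such primes contribute $O(\Delta^4P^{-1/4})$ to the outer averages in \eqref{eq:first} and \eqref{eq:second}.

\textbf{Estimating the defect.} We need a weighted Bessel inequality. If unit vectors $\phi_i$ have pairwise inner products at most $\varpi$ in absolute value, and $\omega_i\ge0$, then
\begin{equation}\label{eq:bessel}
\sum_i\omega_i|\langle u,\phi_i\rangle|^2\le\Big(\max_i\omega_i+\varpi\sum_i\omega_i\Big)\|u\|^2 .
\end{equation}
To see this, split the Gram matrix of the vectors $\sqrt{\omega_i}\phi_i$ into its diagonal and the remainder, and bound the remainder in the Hilbert--Schmidt norm.

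Fix a remaining $x$, put $t=ex$, and let $\Sigma$ be a set of at most $P^\theta$ non-real characters modulo $x$. Define
\[
\mathcal N(F,G)=\Big(\sum_{\psi\in\Sigma}|I(\psi,\overline\psi)|^2\Big)^{1/2}.
\]
By the triangle inequality,
\[
\mathcal N(f,g)\le\mathcal N(f^\sharp,g^1)+\mathcal N(f^\flat,g)+\mathcal N(f^0,g)+\mathcal N(f^\sharp,g^0).
\]

For the first term, use \eqref{eq:first}. If $q$ is not the conductor of a $\cP$-large character, then \eqref{eq:bessel} applies to the functions $\psi\overline\xi$ on $\cP$, indexed by pairs $(\psi,\xi)$. The weights $|\widehat{g^1_q}(\xi)|^2$ are at most $\lambda^2$, and total at most $P^\theta\Delta^2$. If $p$ is not the conductor of a $\cQ$-large character, then $\EE_q|f_p^\sharp(t\overline q)|^2\le\mu^2+J^2\varpi$. Hence
\[
\mathcal N(f^\sharp,g^1)^2\le(\lambda^2+P^\theta\Delta^2\varpi)(\mu^2+J^2\varpi)+O(P^{-1/5})=\lambda^2\mu^2+O(P^{-1/25}).
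\]

For the second term, use \eqref{eq:second}, and apply \eqref{eq:bessel} to the functions $\overline{\psi\chi}$ on $\cQ$. This gives
\[
\mathcal N(f^\flat,g)^2\le(\mu^2/J+P^\theta\Delta^2\varpi)P^{\alpha/5}+O(P^{-1/5})\ll P^{-3\alpha/5}.
\]

For the third term, quadratic reciprocity gives $f_p^0(t\overline q)=1\pm\beta_p\kron p{xq}$, with a sign independent of $p$. Since $\psi$ is non-real, both $\psi\overline\xi$ and $\psi\overline\xi\kron\cdot{xq}$ have conductor divisible by $x$. The inner averages in \eqref{eq:first} are therefore at most $2\varpi$, and $\mathcal N(f^0,g)^2\ll P^{-1/25}$. The fourth term is treated in the same way, using \eqref{eq:second} and $g_q^0(t\overline p)=1\pm\beta_q\kron q{xp}$. Altogether,
\begin{equation}\label{eq:defect}
\mathcal N(f,g)\le\lambda\mu+O(P^{-3\alpha/10}).
\end{equation}

Now give the residue $-e_1p\,\overline{e_2q}$ a weight proportional to $W_t(p,q)$, normalized to have mean $1$ modulo $x$. The Fourier coefficient at $\overline\psi$ has absolute value $|I(\psi,\overline\psi)|/\EE_{p,q}W_t$, where $(F,G)=(f,g)$. So \eqref{eq:mass} and \eqref{eq:defect} give the stated defect. Distinct pairs $(p,q)$ give distinct residues because $4PQ<x$. The height is therefore $O(TP^{2\theta}/(|\cP||\cQ|))$, which is at most $P^{10}$. Only $O(TP^{-1/3})$ primes were discarded, so the ensemble is full.
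\end{proof}

We now iterate. Since $\lambda=1$ is always allowed, the defect stays bounded as the scale grows. A bounded defect forces $\lambda<1$ on suitable primes, and then the defect decays. Fix a large $X_0$ and put $X_k=X_0^{D^k}$.

\begin{proposition}\label{prop:uniform}
Let $\tau_R$ be as in Lemma~\ref{lem:split}. For all large $k$, there is an ensemble of type $\tau_R$ in $V\Gamma B$ at scale $X=X_k$ whose $X^\alpha$-defect is at most $\exp(-(\log X)^{1/100})$.
\end{proposition}

\begin{proof}
Put $s_k=(-1)^k$ and $\epsilon_k=X_k^{-\alpha/4}$. We construct ensembles $U_k$ of type $V^{2s_k}$ in $V\Gamma V$ at scale $X_k$, with height at most $X_k^\theta$ and $X_k^\alpha$-defect at most $\mu_k$. Take $U_0$ basic. By Parseval's identity we may take $\mu_0=X_0^{6\rho}$.

\textbf{The recursion.} We first define an ensemble $H_k$ of type $V^{-4s_k}$ at scale $X_k^{D-10}$. For $k\le2$, take it to be basic. For $k\ge3$, apply Proposition~\ref{prop:step}, with $P=X_{k-3}$ and $\lambda=1$, to $U_{k-3}$ and a basic ensemble of type $V^{-2s_k}$ at scale $X_k^{D-10}/P^{10}$. This is permitted because $11\rho D^4<\alpha/10$. In all cases $H_k$ is full and has height at most $X_k^{\alpha/10}$. For $k\ge3$,
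\begin{equation}\label{eq:H}
\text{the $X_{k-3}^\theta$-defect of $H_k$ is at most }\mu_{k-3}+\epsilon_{k-3}.
\end{equation}

Fix an integer $n_0>4(\mu_0+2)^2$. For even $k$, the type of $H_k$ is $V^{-4}$, and $e(V^{-4})=c(V^4)=-c(V^{-4})$. Its primes therefore lie in the class $-1$ modulo $M/c(V^4)$. For all sufficiently large even $k$, keep only those primes which are also $-1$ modulo $(2n_0)!$. Since $H_k$ was full, it remains an ensemble.

Let $\lambda_k\le1$ be the $1$-defect of $H_k$. Apply Proposition~\ref{prop:step} to $U_k$ and $H_k$. Since $X_k^{10}=X_{k+1}^\theta$ and $X_k^\theta=X_{k+1}^\alpha$, this gives $U_{k+1}$, with
\begin{equation}\label{eq:recursion}
\mu_{k+1}=\lambda_k\mu_k+\epsilon_k .
\end{equation}
In particular, $\mu_k\le\mu_0+1\le X_0^{\alpha/10}$ for all $k$, so the construction continues indefinitely.

\textbf{A fixed gap.} Let $k$ be large and even, let $g_q$ belong to $H_k$, and let $\xi$ be non-real modulo $q$. The only divisors of $q-1$ up to $2n_0$ are $1$ and $2$. So $\xi$ has order greater than $2n_0$, and $\xi,\xi^2,\dots,\xi^{n_0}$ are distinct and non-real.

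Suppose $|\widehat g_q(\xi)|\ge1-1/(2n_0^2)$. As $g_q$ is a probability density, the inequality $1-\cos j\phi\le j^2(1-\cos\phi)$ gives $|\widehat g_q(\xi^j)|\ge1/2$ for $1\le j\le n_0$. Then \eqref{eq:H} gives $n_0/4\le(\mu_0+2)^2$, a contradiction. Thus $\lambda_k\le1-1/(2n_0^2)$ for large even $k$, and \eqref{eq:recursion} shows that $\mu_k\to0$.

\textbf{The rate of decay.} Put $\mu_k^*=\sup_{i\ge k}\mu_i$. By \eqref{eq:H}, we have $\lambda_k\le\mu_{k-3}+\epsilon_{k-3}$, so $\mu^*_{k+4}\le(\mu_k^*)^2+2\epsilon_k$ for large $k$. If $k_0$ is large enough, induction on $j$ gives $\mu^*_{k_0+4j}\le2^{-1-2^j}$. Hence $\mu_k\le\exp(-c\,2^{k/4})$ for some $c>0$ and all large $k$.

Finally, apply Proposition~\ref{prop:step} to $U_k$ and a basic ensemble of type $V^{-2s_k}\tau_R$ in $V\Gamma B$ at scale $X_k^{D-10}$. The result has scale $X_{k+1}$ and $X_{k+1}^\alpha$-defect at most $\mu_k+\epsilon_k$. This suffices, since $D^{1/100}<2^{1/4}$.
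\end{proof}

\section{Sufficient conditions for integers to be represented}\label{sec:sieve}

Fix $\tau_L,\tau_R$ as in Lemma~\ref{lem:split}. Let $N$ be large, and let $z,Z$ satisfy
\[
z\ge(\log\log N)^{100/\eta},\qquad 3z\le Z\le\exp(z^{\eta/2}).
\]
Choose $X$ among the $X_k$ with $z^\eta\le\log X<Dz^\eta$, and put
\[
Y=X^{1-\alpha/4},\qquad h=\lfloor z^{1-\eta}\rfloor,\qquad \mu=\exp(-(\log X)^{1/100}).
\]
Let $(f_x)_{x\in\cX}$ be the ensemble of Proposition~\ref{prop:uniform}, and let $\beta_x\in[-1,1]$ be the coefficient of the quadratic character in $f_x$. For each permitted sign $s$, fix measures $\nu_y$ as in Lemma~\ref{lem:basic}, with $C=A$, $\tau=\tau_L$, and $Y$ in place of $X$.

\begin{definition}
A \emph{test} for an integer $n$ consists of a permitted sign $s$ and two sets of size $h$:
\begin{itemize}
\item a set $\cA_0$ of integers $\pi$ of one sign, positive in (S), such that $|\pi|\in[Z,2Z]$ is prime and $e_L\pi\equiv c(\tau_L)\Mod M$;
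\item a set $\cA_1$ of primes $p\in[z,2z]$ with $p\equiv1\Mod M$.
\end{itemize}
We require $\kron n{|\pi|}$ to be constant and nonzero on $\cA_0$, and $\kron np$ to be constant and nonzero on $\cA_1$. A \emph{record} of $n$ is a test together with the residues of $n$ modulo these $2h$ primes. The \emph{sign} of the test is
\begin{equation}\label{eq:testsign}
\varsigma=\varsigma_0\kron n{|\pi|}\cdot\begin{cases}\sgn\pi&\text{if }s=+1,\\1&\text{if }s=-1,\end{cases}
\end{equation}
where $\varsigma_0$ is the constant of Lemma~\ref{lem:sign} for the matrices underlying the $\nu_y$. With the other choices fixed, $\varsigma_0$ depends only on $s$.
\end{definition}

\begin{lemma}\label{lem:confine}
Fix a record, with sign $\varsigma$. For all but $o(|\cX|)$ primes $x\in\cX$, uniformly in the record, there is a set $\Omega_x$ of at most $2x\mu^2$ classes modulo $x$ with the following property. Suppose that $n$ has this record, that $n\equiv c(\tau_L\tau_R)\Mod{we_Le_R}$, and that $n>X^3$ in \textup{(S)}. If
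\begin{equation}\label{eq:rightsign}
x\nmid n,\qquad \beta_x\varsigma\kron{e_Ln}x\ge0,
\end{equation}
and $n\bmod x\notin\Omega_x$, then $n\in\cS$.
\end{lemma}

\begin{proof}
\textbf{Choosing smooth moduli.} Let $k$ be the largest even integer with $2e_LZ(2z)^k\le Y$. Then $k\ll z^\eta$, while $2^k$ and $Z$ are $Y^{o(1)}$, and $z^k=Y^{1-o(1)}$. Consider the integers
\[
y=\pi p_1\cdots p_k,\qquad \pi\in\cA_0,\quad p_1,\dots,p_k\in\cA_1\text{ distinct}.
\]
There are at least $(h/k)^k\ge Y^{1-3\eta}$ of them. They satisfy $e_Ly\equiv c(\tau_L)\Mod M$ and $Y^{1-\rho}\le e_L|y|\le Y$. Since $3\eta<\rho/20$, the measure $\nu_y$ exists for at least half of them.

Choose such a $y$ uniformly at random, choose $r_1$ according to $\nu_y$, and put $r=n\,\overline{e_Rr_1}\bmod y$. The law $\PP$ of $(|y|,r)$ depends only on the record. We apply Lemma~\ref{lem:variance} to it.

Let $u(m)=\PP(m\mid y)$. Suppose $m$ has $i\le1$ prime factors from $\cA_0$ and $j$ from $\cA_1$. Then $u(m)\le2h^{-i}(k/h)^j$, and the sum of $u(m)$ over all $m$ of this shape is $\binom kj$. Consequently
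\[
\sum_{m>1}u(m)^2\ll\frac{k^2}h,\qquad\sum_mu(m)=Y^{o(1)},\qquad u(m)\le m^{-1+3\eta}\quad\text{for }m>Y^{\rho/100}.
\]

Let $b(m)$ be the largest mass of a class modulo $m$ under any of these $\nu_y$ with $m\mid y$. The innermost sum in Lemma~\ref{lem:variance} is at most $u(m)^2b(m)$. By Lemma~\ref{lem:basic}, we have $b(m)\le Y^{10\rho}/m$ for all $m$, and $b(m)\ll m^{-1}\log X$ for $m\le Y^{\rho/100}$. A larger $m$ has a divisor in $[Y^{\rho/200},Y^{\rho/100}]$, so $b(m)\ll Y^{-\rho/200}\log X$. Considering $m\le Y^{20\rho}$ and $m>Y^{20\rho}$ separately, we get $b(m)\ll m^{-1/4000}\log X$. Therefore
\begin{align*}
\sum_{x\le2X}|\cR(x)-1|^2&\ll\frac{Xk^2(\log X)^2}h+X^{o(1)}\max_{Y^{\rho/100}<m\le Y}\big(Xm^{3\eta-1/4000}+m^{1+3\eta}Y^{10\rho}\big)\\
&=o\big(X/(\log X)^2\big).
\end{align*}
So $\cR(x)\ge1/2$ for all but $o(|\cX|)$ primes $x\in\cX$. Fix such an $x$, and let $\cY_x$ be the set of $y$ with $\nu_y(n\,\overline{e_Rx})>0$. Each $y$ contributes at most $2Y^{3\eta+10\rho-1}$ to $\cR(x)$, so $|\cY_x|\ge X^{1-\alpha/2}$. The elements of $\cY_x$ are distinct units modulo $x$. By Lemma~\ref{lem:sign} and the evenness of $k$, they all satisfy $\kron yx=\varsigma$.

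\textbf{Confining $n$ modulo $x$.} Write $f_x=1+\beta_x\kron\cdot x+f_x^1$, and define
\[
\Omega_x=\big\{a\in(\ZZ/x\ZZ)^\times:\ |\EE_{y\in\cY_x}f_x^1(e_Ly\overline a)|\ge1\big\}.
\]
Suppose $n\notin\cS$. Then $f_x(e_Ly\overline n)=0$ for every $y\in\cY_x$, since otherwise Lemma~\ref{lem:glue} would give $n\in c(A\Gamma B)$. Under \eqref{eq:rightsign}, the two real characters contribute at least $1$ to $f_x$ at each of these points. Hence $n\bmod x\in\Omega_x$.

Put $J=\lfloor X^\alpha\rfloor$. The squares of the $J$ largest values $|\widehat f_x(\chi)|$ with $\chi$ non-real total at most $\mu^2$, and each remaining square is at most $\mu^2/J$. By Parseval's identity,
\[
\frac{|\Omega_x|}{x-1}\le\sum_{\chi^2\ne1}|\widehat f_x(\chi)|^2\,|\EE_{y\in\cY_x}\chi(y)|^2\le\mu^2+\frac{\mu^2}J\cdot\frac x{|\cY_x|}\le2\mu^2.\qedhere
\]
\end{proof}

Call $n$ \emph{testable} if $n\equiv c(\tau_L\tau_R)\Mod{we_Le_R}$ and $n$ has two tests, possibly equal, such that each $x\in\cX$ not dividing $n$ satisfies \eqref{eq:rightsign} for at least one of them. Two tests of opposite signs always have this last property.

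\begin{proposition}\label{prop:sieve}
At most $\exp(z^{1-\eta/3})$ testable integers $n$ with $|n|\le N$, taken positive in \textup{(S)}, lie outside $\cS$.
\end{proposition}

\begin{proof}
Fix a pair of records. Let $\mathcal B$ be the set of $n\notin\cS$ with $X^3<|n|\le N$ which are testable by means of these records. By Lemma~\ref{lem:confine}, for at least half of the $x\in\cX$, the set $\mathcal B$ occupies at most $1+4x\mu^2\le9X\mu^2$ classes modulo $x$.

We now use Gallagher's argument. Suppose $|\mathcal B|\ge X$. For each such $x$, Cauchy--Schwarz gives at least $|\mathcal B|^2/(18X\mu^2)$ ordered pairs of distinct elements of $\mathcal B$ which are congruent modulo $x$. The difference of a pair has at most $\log(2N)$ prime factors in $\cX$. Hence
\[
\frac1{36\mu^2(\log X)^2}\le\log(2N).
\]
This is false for large $N$, because $\mu^{-1}\ge\exp(z^{\eta/100})\ge\log N$ and $\mu^{-1}/(\log X)^2\to\infty$. Thus $|\mathcal B|<X$.

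There are $Z^{O(h)}=\exp(O(z^{1-\eta/2}))$ pairs of records, and $X^3=\exp(O(z^\eta))$. The proposition follows.
\end{proof}

\section{Proof of Theorems \ref{thm:group} and \ref{thm:semigroup}}\label{sec:proofs}

By Lemma~\ref{lem:split}, it suffices to fix one of finitely many pairs $(\tau_L,\tau_R)$ and treat the integers $n\equiv c(\tau_L\tau_R)\Mod M$. It remains to find tests of opposite signs.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Take $Z=3z$, and suppose $n\ne0$ has at most $z/(\log z)^2$ prime factors. The prime number theorem in progressions and the pigeonhole principle give a set $\cA_1$, a positive set $\cA_0^+$ and a negative set $\cA_0^-$ as in the definition of a test. If $\kron n{|\pi|}$ takes opposite values on $\cA_0^+$ and $\cA_0^-$, use $s=-1$ for both. If it takes the same value, use $s=+1$ for both. By \eqref{eq:testsign}, the two tests have opposite signs, so $n$ is testable.

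With $z=(\log N)^{1+\eta/4}$, this applies to every nonzero $|n|\le N$. Proposition~\ref{prop:sieve} then leaves at most $\exp((\log N)^{1-\eta/12})\le\cE(N)$ exceptions. For prime $n$, we may take $z=(\log\log N)^{100/\eta}$. Since $100/\eta=1/\kappa$, this gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semigroup}]
Take $z=(\log N)^{1+\eta/4}$ and $Z=\exp((\log N)^{\eta/2})$. Let $\cD(N)$ be the set of squarefree $d\le N$ such that, for some unit $u$ modulo $M$,
\begin{equation}\label{eq:biased}
\Big|\EE_{p\in[Z,2Z],\ p\equiv u\Mod M}\kron dp\Big|>\frac12,
\end{equation}
where $p$ runs over primes. If the squarefree part of $n\le N$ is not in $\cD(N)$, then $\kron np$ takes each sign on $\gg Z/\log Z$ primes of $[Z,2Z]$ in each reduced class. So $n$ has tests of opposite signs, and Proposition~\ref{prop:sieve} gives (1).

Distinct squarefree $d\le N$ give distinct primitive characters of conductor at most $4N$. Let $k=\lceil2\log(4N)/\log Z\rceil$, and apply the multiplicative large sieve to the $k$th power of the average in \eqref{eq:biased}. For some constant $C$, this gives
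\[
|\cD(N)|\ll(Ck\log Z)^k=\exp\big(O((\log N)^{1-\eta/2}\log\log N)\big)\ll\cE(N).
\]
If $d\nmid M$, then $\kron d\cdot\chi$ is nonprincipal for every character $\chi$ modulo $M$. When also $d\le\log N=(\log Z)^{2/\eta}$, the Siegel--Walfisz theorem rules out \eqref{eq:biased}. This proves (2).

Under (Z), the explicit formula bounds the sum of any of these nonprincipal characters over the primes in $[Z,2Z]$ by $O(Z^{\sigma_1}(\log N)^2)$, for some fixed $\sigma_1<1$. This rules out \eqref{eq:biased} for every $d\le N$ with $d\nmid M$, and proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:powers}]
If $j$ is even, the squarefree part of $am^j$ is fixed and does not divide $M$. It therefore lies outside $\cD(N)$ for large $N$. If $j$ is odd, each square class contains $O(N^{1/(2j)})$ of the numbers $am^j\le N$. In both cases, Theorem~\ref{thm:semigroup} leaves $O(N^{1/(2j)}\cE(N))=o(N^{1/j})$ exceptions.
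\end{proof}

\section{An explicit orbit}\label{sec:explicit}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We first check that $\delta(\Gamma'_m)\to1$. The group $\Gamma_1(4)$ contains $\gg T^2$ nonnegative matrices of norm at most $T$. Multiplication by a fixed nonnegative element of $\Gamma_1(4)\setminus\Psi$ carries those outside $\Psi$ into $\Psi$ \cite[Section 7.1]{RS}. So $\Psi$ also has $\gg T^2$ elements of norm at most $T$, and the same is true of $L\Psi R^4$. As words in $L$ and $R$, these have $O(\log T)$ maximal runs of equal letters.

Take $T=m$, and choose $\gg m^2/\log m$ such elements of $L\Psi R^4$ with the same number of runs. They begin with $L$ and end with $R$, so they generate a free subsemigroup of $\Gamma'_m$. A product of $k$ of them has norm at most $(2m)^k$. Hence $\delta(\Gamma'_m)\ge1-o(1)$.

Now let $\Gamma=\Gamma'_m$, $\ell=(1,0)$ and $v=\smcol23$. We may take
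\[
w=1,\qquad V=R^4,\qquad A=\sm0{-1}10,\qquad B=\sm2132,
\]
so that $M$ is a power of $2$. Every positive integer is admissible by \cite[Proposition 2.12]{RS}, and no square is represented by \cite[Theorem 2.5]{RS}. In view of Theorem~\ref{thm:semigroup}, it remains to treat the integers $n=2j^2$.

Take $\tau_L=A$ and $\tau_R=B$. All of $AV^i$ and $V^iB$ have odd lower left entry, so they are good, and $we_Le_R=1$. Take $z=(\log N)^{1+\eta/4}$ and $Z=3z$, so that $n$ has a test. The moduli in Section~\ref{sec:sieve} satisfy $y\equiv1$ and $x\equiv3\Mod8$.

Since $\Psi$ preserves the symbol $\kron23=-1$, each $f_x$ is supported on non-residues, and $\beta_x=-1$. The top row $(y,r_1)$ of an element of $\Psi$ has $\kron{r_1}y=\kron y{r_1}=1$. So the congruence $n\equiv xr_1\Mod y$ gives
\[
\varsigma=\kron yx=\kron xy=\kron ny=\kron2y=1 .
\]
If $x\nmid n$, then $\kron nx=\kron2x=-1$. Thus \eqref{eq:rightsign} holds, $n$ is testable, and Proposition~\ref{prop:sieve} completes the proof.
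\end{proof}

\section{Subgroups of $\SL(2,\ZZ)$ without reciprocity obstructions}\label{sec:groups}

To produce a square, one progression is enough, and only Section~\ref{sec:glue} is needed.

\begin{proof}[Proof of Theorem~\ref{thm:squares}]
Suppose $m_0^2$ is $M$-admissible, and choose $\tau_L,\tau_R$ by Lemma~\ref{lem:split}. There is $\gamma'\in A\Gamma$ with $\gamma'\equiv\tau_LV^{-1}\Mod M$ and positive modulus $q$. Indeed, take $\gamma'=\gamma L^kV$ with $\gamma\equiv\tau_LV^{-2}$, and with $k\in M\ZZ$ large and of the appropriate sign. Gluing $\gamma'$ to $V$ gives elements of $A\Gamma$ of type $\tau_L$ whose modulus $y$ is any integer, of either sign, in a certain reduced class modulo $qM/e_L$. Call the residue $r_1$.

Similarly, take $\gamma''\in\Gamma B$ congruent to $V^{-1}\tau_R$, with modulus $q''$. Gluing $V$ to $\gamma''$ gives elements of $\Gamma B$ of type $\tau_R$ whose modulus $x$ is any integer in a reduced class modulo $|q''|M/e_R$. The residue is $r_2=-c_0\overline{c(\gamma'')}$. By quadratic reciprocity, $\kron{e_Lr_2}x$ has a constant value $\epsilon$ for positive $x$ in this class.

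By Dirichlet's theorem, choose $y$ with $|y|$ a prime not dividing $q''$, and with $\sgn y=\varsigma_0\epsilon$, where $\varsigma_0$ is the constant of Lemma~\ref{lem:sign}. Then choose a prime $x$ in its class with $e_Rxr_1\equiv1\Mod y$. Lemma~\ref{lem:sign}, with $n=1$, gives $\kron yx=\epsilon$. Hence $e_Ly\overline{r_2}$ is a square modulo $x$. By Lemma~\ref{lem:glue}, the set $\cS$ contains every $t$ with
\[
t\equiv m_0^2\Mod M,\qquad t\equiv1\Mod y,\qquad t\equiv e_Ly\overline{r_2}\Mod x.
\]
By the Chinese remainder theorem, infinitely many such $t$ are squares.
\end{proof}

Our bounds for the exceptional set do not reach the semigroup $\langle L,R^4\rangle^+$ of \cite[Conjecture 2.14]{RS}, whose dimension is about $0.72$. Nor do they reach continued fractions with a finite alphabet, which have no parabolic element. Even for $\delta$ close to $1$, the sieve compares exceptional integers with one another, and so cannot exclude a single one.

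\begin{question}
Is the exceptional set in Theorem~\ref{thm:group} finite?
\end{question}

\end{document}
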